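\documentclass[leqno,11pt]{article}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{thmstar}{Theorem}
\renewcommand{\thethmstar}{\Alph{thmstar}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\ot}{\otimes}
\newcommand{\ri}{\mathrm{i}}
\newcommand{\rS}{\mathrm{S}}
\newcommand{\rM}{\mathrm{M}}
\newcommand{\cont}{\mathrm{C}}
\newcommand{\Cstar}{\mathrm{C}^*}
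\newcommand{\Fix}{\mathrm{Fix}}
\newcommand{\NC}{\mathrm{NC}}
\newcommand{\wh}{\widehat}

\begin{document}

\begin{center}
{\LARGE\bf Hadamard subfactors with Temperley--Lieb standard invariant and semi-direct product quantum groups\par}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
A complex Hadamard matrix of order $N$ defines a hyperfinite subfactor of index $N$ and a quantum subgroup of the quantum permutation group $\rS_N^+$. We show that this quantum subgroup can be all of $\rS_N^+$, so that the subfactor has Temperley--Lieb standard invariant and principal graph $A_\infty$. This happens in every even order $N\geq 6$ and in every order with at least three prime factors. The examples are deformations of Fourier matrices. To first order, such a deformation is governed by several semi-direct products of a group dual by a permutation group, and we prove that these generate $\rS_N^+$. For orders with at least three prime factors the matrices are explicit.
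\end{abstract}

\section{Introduction}

A complex Hadamard matrix is a square matrix with entries of modulus one and pairwise orthogonal rows. Popa observed that such a matrix describes a commuting square of maximal abelian subalgebras \cite{Pop83}. The basic construction turns this square into an irreducible subfactor of the hyperfinite II$_1$ factor, whose index is the order of the matrix \cite{JS97}. In this article we show that the standard invariant of a Hadamard subfactor can be the smallest possible one, the Temperley--Lieb invariant.

The problem of determining the standard invariants of Hadamard subfactors was put forward by Jones \cite{Jon99}. Each higher relative commutant is the solution space of a finite linear system, but the systems grow exponentially and there are infinitely many of them. Computations of Jones and of Nicoara \cite{Jon99,Nic10} show that the first few relative commutants often contain nothing beyond the Temperley--Lieb algebra. This raises the question whether there is a Hadamard matrix for which all of them do so. Banica associated with a Hadamard matrix $H$ of order $N$ a quantum subgroup $G_H$ of Wang's quantum permutation group $\rS_N^+$ that encodes the standard invariant \cite{Wan98,Ban00,BBS09}. In these terms, the question is whether $G_H=\rS_N^+$ can occur. To our knowledge, no example of order $N\geq 3$ was known.

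Let us recall the closest results. The quantum group of the Fourier matrix of a finite abelian group is that group itself. For Di\c{t}\u{a}'s deformed tensor products of Fourier matrices \cite{Dit04}, the subfactors were described by Burstein \cite{Bur15} and the generic quantum groups by Banica and Bichon \cite{BB15}. These examples have intermediate subfactors and are governed by virtually abelian groups. Montgomery proved that some further Hadamard subfactors have infinite depth \cite{Mon}. Brannan, Chirvasitu and Freslon found inner faithful matrix models of $\rS_N^+$ for large $N$ \cite{BCF20}, but their models are not required to come from Hadamard matrices.

Our main result answers the question for a set of orders of density one.

\begin{thmstar}[See Theorem \ref{thm:main}]\label{thm:A}
Let $N\geq 6$ be even, or let $N$ have at least three prime factors, counted with multiplicity. Then there is a complex Hadamard matrix $H$ of order $N$ such that $G_H=\rS_N^+$. Its subfactor has Temperley--Lieb standard invariant and principal graph $A_\infty$.
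\end{thmstar}

There is no such matrix of order $3$, $4$ or $5$. If $N$ has at least three prime factors, the examples can be written down. Here is the smallest one.

\begin{thmstar}[See Theorem \ref{thm:three-primes} and Example \ref{ex:eight}]\label{thm:B}
For every transcendental number $q$ of modulus one, the quantum group of the Hadamard matrix
\[
\left(\begin{array}{rrrrrrrr}
1&1&1&1&1&1&1&1\\
q&-q&1&-1&q&-q&1&-1\\
q&q&-q&-q&1&1&-1&-1\\
q&-q&-1&1&q&-q&-1&1\\
q&1&q&1&-q&-1&-q&-1\\
q&-1&q&-1&-q&1&-q&1\\
q&q&-q&-q&-1&-1&1&1\\
1&-1&-1&1&-1&1&1&-1
\end{array}\right)
\]
is $\rS_8^+$.
\end{thmstar}

The proof involves quantum groups of a kind considered by Raum and Weber \cite{RW15}. In their study of the semi-direct products $\Cstar(\Gamma)\Join\cont(\rS_n)$, they read labelled partitions as words in $\ZZ_2^{*n}$. Intertwining relations then become relations of a quotient group $\Gamma$, these relations are stable under identification of letters, and questions about intertwiners can be decided inside $\Gamma$. A similar dictionary, for $\ZZ_p^{*n}$ with $p$ any prime, describes the derivative of the equations that define the standard invariant of a deformed Fourier matrix. The differentiated equations say exactly that certain words are trivial in a group $\Gamma_{p,n}$ of affine transformations. For $p=2$ this is one of the strongly symmetric reflection groups of \cite{RW15}. Passing to the abelianisation of $\Gamma_{p,n}$ then yields invariance under permutations of small support, which the undeformed matrix does not provide.

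A single deformation can produce one such semi-direct product for each of several subgroups of prime order. We call a generator of such a subgroup \emph{full} (see Definition \ref{def:full}). Fullness depends only on the tangent vector of the deformation.

\begin{thmstar}[See Theorem \ref{thm:criterion}]\label{thm:C}
Let $V$ be an abelian group of composite order $N\geq 6$, and let $H(t)$ be a real analytic curve of complex Hadamard matrices through the Fourier matrix of $V$. If $V$ is generated by full elements of prime order, then $G_{H(t)}=\rS_N^+$ for all but countably many $t$.
\end{thmstar}

To prove this, we show in Section \ref{sec:semi-direct} that the semi-direct products in question generate a non-classical quantum permutation of four points. From there, theorems of Banica \cite{Ban21} and of Brannan, Chirvasitu and Freslon \cite{BCF20} lead to $\rS_N^+$. The first order computation is carried out in Section \ref{sec:deformations}, and Section \ref{sec:applications} constructs curves to which Theorem \ref{thm:C} applies. Our results do not cover real Hadamard matrices, nor orders that are prime or a product of two odd primes.

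\section{Preliminaries}

Throughout, $I$ is a set with $N$ elements and $(e_x)_{x\in I}$ is the standard basis of $\CC^I$. We identify a permutation $g$ of $I$ with the matrix $e_x\mapsto e_{g(x)}$, and a function $\psi:I\to\CC$ with a diagonal matrix. So $\psi$ commutes with $g$ if and only if it is constant on the cycles of $g$. A vector in $(\CC^I)^{\ot k}$ is regarded as a function on the words of length $k$ in the alphabet $I$.

\subsection{Quantum permutation groups}

A \emph{magic unitary} is a matrix $Q=(Q_{xy})_{x,y\in I}$ of projections in a unital $\Cstar$-algebra such that every row and every column sums to $1$. Permutation matrices are examples. The algebra $\cont(\rS_N^+)$ is generated by the entries of a universal magic unitary $u$, and its comultiplication is $u_{xy}\mapsto\sum_z u_{xz}\ot u_{zy}$ \cite{Wan98}.

We say that $Q$ \emph{fixes} $\xi\in(\CC^I)^{\ot k}$ if
\begin{equation}\label{eq:fix}
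\sum_{y_1,\dotsc,y_k}\xi(y_1,\dotsc,y_k)\,Q_{x_1y_1}\dotsm Q_{x_ky_k}=\xi(x_1,\dotsc,x_k)\,1
\end{equation}
for all $x_1,\dotsc,x_k\in I$. These vectors form a linear space $\Fix_k(Q)$. For a partition $\pi$ of $\{1,\dotsc,k\}$, let $T_\pi$ be the indicator function of the words that are constant on every block of $\pi$. We write $\NC_k$ for the span of the $T_\pi$ with $\pi$ non-crossing.

\begin{theorem}[See \cite{Ban99,BS09}]\label{thm:NC}
We have $\Fix_k(u)=\NC_k$. In particular, $\NC_k\subset\Fix_k(Q)$ for every magic unitary $Q$. If $N\geq 4$, the vectors $T_\pi$ with $\pi$ non-crossing are linearly independent.
\end{theorem}

The next statement is a form of Tannaka--Krein duality.

\begin{theorem}[See \cite{BB10}]\label{thm:hopf-image}
For every magic unitary $Q$ there is a smallest quantum subgroup $G_Q\subset\rS_N^+$ through which the representation $u_{xy}\mapsto Q_{xy}$ factors. The space of fixed vectors of the $k$-th tensor power of its fundamental corepresentation is $\Fix_k(Q)$. Moreover, $G_Q=\rS_N^+$ if and only if $\Fix_k(Q)=\NC_k$ for all $k$.
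\end{theorem}

\subsection{Hadamard matrices and their subfactors}

Let $H$ be a complex Hadamard matrix with rows $H_x\in\TT^N$, $x\in I$. Denote by $P_{xy}\in\rM_N(\CC)$ the orthogonal projection onto the line through the entrywise quotient $H_x/H_y$. Then $P=(P_{xy})$ is a magic unitary. We put $G_H=G_P$ and $\Fix_k(H)=\Fix_k(P)$.

Let $\Delta\subset\rM_N(\CC)$ be the diagonal subalgebra. Iterating the basic construction for this inclusion gives the hyperfinite II$_1$ factor $M$. The algebra $H\Delta H^{-1}$ and the Jones projections generate a subfactor $M_H\subset M$ of index $N$, the \emph{Hadamard subfactor} of $H$. Some authors attach this subfactor to the transpose or the adjoint of $H$. Let $M_H\subset M=M_0\subset M_1\subset\dotsb$ be its Jones tower.

\begin{theorem}[See \cite{Jon99,Ban00,BBS09}]\label{thm:subfactor}
For all $k\geq 1$ we have $\dim(M_H'\cap M_{k-1})=\dim\Fix_k(H)$.
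\end{theorem}

For $N\geq 4$, the Temperley--Lieb subalgebra of $M_H'\cap M_{k-1}$ and the space $\NC_k$ both have the $k$-th Catalan number as their dimension. Hence the standard invariant of $M_H\subset M$ is Temperley--Lieb if and only if $G_H=\rS_N^+$.

\subsection{Topological generation}

We use the following theorem of Banica, which rests on the classification of subfactors of index~$5$ \cite{IMPPS15}.

\begin{theorem}[See \cite{Ban21}]\label{thm:five}
If $\rS_5\subset G\subset\rS_5^+$ is an intermediate compact quantum group, then $G=\rS_5$ or $G=\rS_5^+$.
\end{theorem}

The next proposition is a consequence of this theorem and of \cite{BCF20}. We recall the argument of Brannan, Chirvasitu and Freslon in the form that we need.

\begin{proposition}\label{prop:four-points}
Let $N\geq 5$, and let $Q$ be a magic unitary whose entries do not all commute and such that $Q_{xx}=1$ for all $x$ outside a set of four points. Then every vector in $(\CC^I)^{\ot k}$ that is fixed by $Q$ and by all permutations lies in $\NC_k$.
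\end{proposition}

\begin{proof}
Take $I=\{1,\dotsc,N\}$, the four points being $1,\dotsc,4$. If $N=5$, apply Theorems \ref{thm:hopf-image} and \ref{thm:five} to the entrywise direct sum of $Q$ and all permutation matrices.

Let $N\geq 6$ and let $\xi$ be fixed. For $B\subset\{1,\dotsc,k\}$, define $\xi_B\in(\CC^{N-1})^{\ot(k-|B|)}$ by evaluating $\xi$ on the words that carry the letter $N$ exactly at the positions in $B$. Since $Q_{NN}=1$, the vector $\xi_B$ is fixed by the upper left corner of $Q$ and by $\rS_{N-1}$. By induction it is a linear combination of non-crossing partition vectors. Subtracting an element of $\NC_k$ from $\xi$, we may therefore assume $\xi_\emptyset=0$. By $\rS_N$-invariance, $\xi$ then vanishes on every word that omits some letter. So every $\xi_B$ vanishes on the words in $\{1,\dotsc,N-2\}$. As $N-2\geq 4$, the linear independence in Theorem \ref{thm:NC} gives $\xi_B=0$. Hence $\xi=0$.
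\end{proof}

\section{Semi-direct product quantum subgroups of $\rS_N^+$}\label{sec:semi-direct}

For a permutation $g$ of $I$ and a function $\psi$ commuting with $g$, we define the \emph{twisted derivation}
\[
\partial_{g,\psi}=\sum_{l=1}^k g^{\ot(l-1)}\ot(1-g)\psi\ot 1^{\ot(k-l)}
\]
on $(\CC^I)^{\ot k}$. It is linear in $\psi$. For every permutation $h$ we have
\begin{equation}\label{eq:basic}
\partial_{g,1}=1-g^{\ot k}
\qquad\text{and}\qquad
h^{\ot k}\,\partial_{g,\psi}\,(h^{-1})^{\ot k}=\partial_{hgh^{-1},\,h\psi h^{-1}} .
\end{equation}
These operators will appear in Section \ref{sec:deformations} as derivatives of the equations \eqref{eq:fix}. Here we describe their common kernels.

\subsection{Twisted derivations and words in $\ZZ_p^{*n}$}

Let $p$ be a prime and $\omega=e^{2\pi\ri/p}$. Denote the standard basis of $\CC^n$ by $c_1,\dotsc,c_n$.

\begin{definition}
The group $\Gamma_{p,n}$ is the group of affine transformations of $\CC^n$ generated by
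\[
s_a:z\mapsto\omega z+(1-\omega)c_a,\qquad a\in\{1,\dotsc,n\}.
\]
\end{definition}

Since $s_a^r(z)=\omega^rz+(1-\omega^r)c_a$, this group is a quotient of $\ZZ_p^{*n}$. The group $\Gamma_{2,2}$ is generated by two distinct point reflections, so it is the infinite dihedral group.

We say that a permutation $g$ of $I$ has \emph{type $(p,n)$} if it has $n$ cycles $C_1,\dotsc,C_n$ of length $p$ and fixes all other points. Write $C_a=\{x_{a,m}\mid m\in\ZZ_p\}$ with $g(x_{a,m})=x_{a,m+1}$. The vectors
\[
b_{a,r}=p^{-1/2}\sum_{m\in\ZZ_p}\omega^{-rm}e_{x_{a,m}},\qquad 1\leq a\leq n,\quad 0\leq r<p,
\]
satisfy $gb_{a,r}=\omega^rb_{a,r}$. Together with the vectors $e_x$ for the fixed points $x$ of $g$, they form an orthonormal basis $\mathcal B$ of $\CC^I$. We label this basis by elements of $\Gamma_{p,n}$, putting $\deg b_{a,r}=s_a^r$ and $\deg e_x=e$. With $E_b$ the projection onto $\CC b$, let
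\[
Q_g=\sum_{b\in\mathcal B}E_b\ot\deg b\ \in\ \rM_N(\CC)\ot\Cstar(\Gamma_{p,n}).
\]
The entry of $Q_g$ at $(x_{a,m},x_{a,m'})$ is the spectral projection $\frac1p\sum_r\omega^{r(m'-m)}s_a^r$ of $s_a$. The diagonal entries at fixed points are $1$, and all other entries vanish. So $Q_g$ is a magic unitary. By construction,
\begin{equation}\label{eq:words}
\Fix_k(Q_g)=\operatorname{span}\{b_1\ot\dotsm\ot b_k\mid b_l\in\mathcal B,\ \deg b_1\dotsm\deg b_k=e\}.
\end{equation}

\begin{remark}
For every map $\alpha$ from $\{1,\dotsc,n\}$ to itself, the linear map $c_a\mapsto c_{\alpha(a)}$ intertwines $s_a$ with $s_{\alpha(a)}$. We will see below that an element of $\Gamma_{p,n}$ is trivial as soon as it fixes $0$. So the relations of $\Gamma_{p,n}$ are stable under identification of letters. In particular $\rS_n$ acts on $\Gamma_{p,n}$, and $Q_g$ together with the permutations $x_{a,m}\mapsto x_{\alpha(a),m}$, $\alpha\in\rS_n$, generates the semi-direct product $\Cstar(\Gamma_{p,n})\Join\cont(\rS_n)$ inside $\rS_N^+$. For $p=2$ this is the description of the half-liberated hyperoctahedral quantum group $H_n^*$ in \cite{RW15}.
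\end{remark}

The proof of the next proposition is in essence a computation of Fox derivatives.

\begin{proposition}\label{prop:words}
Let $g$ have type $(p,n)$ and let $\xi\in(\CC^I)^{\ot k}$. Then the following are equivalent.
\begin{enumerate}
\item[(i)] $\partial_{g,\psi}\,\xi=0$ for all functions $\psi$ commuting with $g$.
\item[(ii)] $\xi$ is fixed by $Q_g$.
\end{enumerate}
If they hold, then $\xi$ is fixed by each of the $n$ individual $p$-cycles of $g$.
\end{proposition}

\begin{proof}
Since $1-g$ vanishes at the fixed points of $g$, it suffices in (i) to consider $\psi=1_{C_a}$. Take a basis tensor $b=b_1\ot\dotsm\ot b_k$ and write $\deg b_l=s_{a_l}^{r_l}$, where $r_l=0$ and $a_l$ is arbitrary if $b_l$ belongs to a fixed point. Then $b$ is an eigenvector of $\partial_{g,1_{C_a}}$ with eigenvalue
\[
\lambda_a=\sum_{l\,:\,a_l=a}\omega^{r_1+\dotsb+r_{l-1}}(1-\omega^{r_l}).
\]
On the other hand, composing the affine maps gives
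\[
s_{a_1}^{r_1}\dotsm s_{a_k}^{r_k}(z)=\omega^{r_1+\dotsb+r_k}z+\sum_a\lambda_ac_a ,
\]
and $\sum_a\lambda_a=1-\omega^{r_1+\dotsb+r_k}$. So the word $\deg b_1\dotsm\deg b_k$ is trivial if and only if all $\lambda_a$ vanish. By \eqref{eq:words}, this proves the equivalence.

The ring homomorphism $\ZZ[\omega]\to\FF_p$ with $\omega\mapsto 1$ sends $\lambda_a/(1-\omega)$ to $\rho_a=\sum_{l:a_l=a}r_l$. So $\lambda_a=0$ implies that $p$ divides $\rho_a$. The cycle of $g$ supported on $C_a$ multiplies $b$ by $\omega^{\rho_a}$, and the last assertion follows.
\end{proof}

\subsection{Generation of $\rS_N^+$}

The permutations $g$ that arise from Hadamard matrices have no fixed points, so Proposition \ref{prop:four-points} does not apply to $Q_g$. We reduce the support by means of a braided commutator. The mechanism is familiar from the quadratic relations of Nichols algebras \cite{AS02}: suitable quadratic expressions in skew-primitive elements are again skew-primitive.

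\begin{lemma}\label{lem:commutator}
Let $g_0,g_1$ be permutations such that $\kappa=g_1g_0$ is an involution, and let $\psi_j$ be a function commuting with $g_j$ for $j=0,1$. Put $g_{j+2}=\kappa g_j\kappa$ and $\psi_{j+2}=\kappa\psi_j\kappa$, with indices in $\ZZ_4$. Then
\[
\sum_{j\in\ZZ_4}(-1)^j\,\partial_{g_{j+1},\psi_{j+1}}\,\partial_{g_j,\psi_j}=\partial_{\kappa,f},
\qquad\text{where } f=(\psi_1-\psi_3)(\psi_0-\psi_2).
\]
\end{lemma}

\begin{proof}
Note that $f$ commutes with $\kappa$. Write $X_j=(1-g_j)\psi_j$. We have $g_{j+1}g_j=\kappa$ for all $j$. Since $g_j$ commutes with $\psi_j$ and $X_j$, it follows that
\begin{equation}\label{eq:shift}
g_{j+1}\psi_j=\psi_{j+2}\,g_{j+1}\qquad\text{and}\qquad g_{j+1}X_j=X_{j+2}\,g_{j+1}.
\end{equation}
Put
\[
Y_j=\sum_{1\leq l<m\leq k}\kappa^{\ot(l-1)}\ot X_{j+1}g_j\ot g_j^{\ot(m-l-1)}\ot X_j\ot 1^{\ot(k-m)} .
\]
We expand the product $\partial_{g_{j+1},\psi_{j+1}}\partial_{g_j,\psi_j}$. The terms in which $X_{j+1}$ acts on an earlier tensor factor than $X_j$ add up to $Y_j$. By \eqref{eq:shift}, the terms in which it acts on a later factor add up to $Y_{j+1}$. So
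\[
\partial_{g_{j+1},\psi_{j+1}}\partial_{g_j,\psi_j}=Y_j+Y_{j+1}+\sum_{l=1}^k\kappa^{\ot(l-1)}\ot X_{j+1}X_j\ot 1^{\ot(k-l)} .
\]
The operators $Y_j$ cancel in the alternating sum. With $\mu_j=\psi_{j+1}\psi_j$, equation \eqref{eq:shift} also gives
\[
X_{j+1}X_j=\psi_{j+1}(1-g_{j+1})\psi_j(1-g_j)=\mu_j-\mu_jg_j-\mu_{j+1}g_{j+1}+\mu_{j+1}\kappa .
\]
The two middle terms cancel in the alternating sum as well, and $\sum_j(-1)^j\mu_j=f$. Hence $\sum_j(-1)^jX_{j+1}X_j=f(1-\kappa)$, as required.
\end{proof}

\begin{theorem}\label{thm:generation}
Let $N\geq 5$ and let $g$ have type $(p,n)$ with $n\geq 2$. Then every vector in $(\CC^I)^{\ot k}$ that is fixed by $Q_g$ and by all even permutations lies in $\NC_k$.
\end{theorem}

\begin{proof}
Let $\xi$ be such a vector.

\textbf{All permutations of type $(p,n)$:}
The centraliser of $g$ contains an odd permutation. If $p=2$, take one of the cycles of $g$. If $p$ is odd, take a product of $p$ transpositions that exchanges two of the cycles. So every permutation $h$ of type $(p,n)$ is conjugate to $g$ by an even permutation. By Proposition \ref{prop:words} and \eqref{eq:basic}, we have $\partial_{h,\psi}\,\xi=0$ for all such $h$ and all $\psi$ commuting with $h$.

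\textbf{A permutation of type $(2,2)$:}
Let $(x_1\,x_2\dotsm x_p)$ and $(y_1\,y_2\dotsm y_p)$ be two cycles of $g$. Put
\[
\kappa=(x_1\,y_1)(x_2\,y_2),\qquad g_1=g,\qquad g_0=g^{-1}\kappa .
\]
Then $g_0$ has the cycles $(x_p\dotsm x_2\,y_1)$ and $(y_p\dotsm y_2\,x_1)$, and it agrees with $g^{-1}$ elsewhere. So $g_0$ has type $(p,n)$. We apply Lemma \ref{lem:commutator} to
\[
\psi_1=1_{\{x_1,x_2,\dotsc,x_p\}}\qquad\text{and}\qquad\psi_0=1_{\{y_1,x_2,\dotsc,x_p\}} .
\]
All four permutations $g_j$ have type $(p,n)$, so $\partial_{\kappa,f}\,\xi=0$. At the points $x_1,y_1,x_2,y_2$, the function $\psi_1-\psi_3$ takes the values $1,-1,1,-1$, and $\psi_0-\psi_2$ takes the values $-1,1,1,-1$. Thus $f=-1$ on $\{x_1,y_1\}$ and $f=1$ on $\{x_2,y_2\}$. Since $\kappa$ is even, \eqref{eq:basic} gives $\partial_{\kappa,1}\,\xi=0$ too. By linearity, $\partial_{\kappa,\psi}\,\xi=0$ for all $\psi$ commuting with $\kappa$.

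\textbf{Conclusion:}
By Proposition \ref{prop:words}, the vector $\xi$ is fixed by $Q_\kappa$ and by the transposition $(x_1\,y_1)$. Hence it is fixed by all permutations. The entries $(1+s_1)/2$ and $(1+s_2)/2$ of $Q_\kappa$ do not commute, because $\Gamma_{2,2}$ is not abelian. Proposition \ref{prop:four-points} now shows that $\xi\in\NC_k$.
\end{proof}

With all permutations in place of the even ones, Theorem \ref{thm:generation} is a special case of the maximality conjecture for $\rS_N\subset\rS_N^+$, for which we refer to \cite{McC26}. We have used only the case $N=5$ of that conjecture.

For a finite abelian group $V$ and $d\in V$, let $\tau_d$ be the permutation $x\mapsto x+d$ of $V$. If $d$ has prime order $p$, then $\tau_d$ has type $(p,|V|/p)$.

\begin{corollary}\label{cor:generation}
Let $V$ be an abelian group of composite order $N\geq 6$, and let $\Sigma$ be a generating set of $V$ that consists of elements of prime order. Then $\bigcap_{d\in\Sigma}\Fix_k(Q_{\tau_d})=\NC_k$.
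\end{corollary}

\begin{proof}
We may assume that distinct elements of $\Sigma$ generate distinct subgroups. Since $N$ is composite, $|\Sigma|\geq 2$. Let $\xi$ lie in the intersection, and take $x\in V$ and $d\neq d'$ in $\Sigma$. By Proposition \ref{prop:words}, the cycles of $\tau_d$ and of $\tau_{d'}$ through $x$ both fix $\xi$. Their supports meet only in $x$, so their commutator is a $3$-cycle on $\{x,x+d,x+d'\}$. As $\Sigma$ generates $V$, these triples form a connected hypergraph on $V$. A family of $3$-cycles with this property generates the alternating group. So $\xi\in\NC_k$ by Theorem \ref{thm:generation}. The other inclusion is part of Theorem \ref{thm:NC}.
\end{proof}

\section{Deformations of Fourier matrices}\label{sec:deformations}

Let $V$ be an abelian group of order $N$. Its \emph{Fourier matrix} is $F_V=(\chi(x))_{x\in V,\chi\in\wh V}$. We equip the functions on $\wh V$ with the inner product $\langle\eta,\eta'\rangle=\frac1N\sum_\chi\eta(\chi)\overline{\eta'(\chi)}$. Then the rows $\epsilon_x:\chi\mapsto\chi(x)$ of $F_V$ form an orthonormal basis, and $\epsilon_x\epsilon_y=\epsilon_{x+y}$.

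By a \emph{deformation} of $F_V$ we mean a real analytic map $t\mapsto H(t)$ from an open interval $U\ni 0$ to the complex Hadamard matrices such that $H(0)=F_V$. A dot denotes the derivative at $t=0$. There are unique functions $\phi_d:V\to\CC$, $d\in V$, such that
\begin{equation}\label{eq:tangent}
\dot H_x=\ri\,\epsilon_xR_x,\qquad R_x=\sum_{d\in V}\phi_d(x)\,\epsilon_d .
\end{equation}
The entries of $H(t)$ have modulus one, so $R_x$ is real valued and $\phi_{-d}=\overline{\phi_d}$. The unit vectors $\eta_{xy}(t)=H(t)_x/H(t)_y$ satisfy
\begin{equation}\label{eq:eta}
\eta_{xy}(t)=\epsilon_{x-y}+\ri t\sum_{d\in V}\bigl(\phi_d(x)-\phi_d(y)\bigr)\epsilon_{x-y+d}+O(t^2).
\end{equation}
For $d\neq 0$, orthogonality of the rows says that $\langle\eta_{x,x+d}(t),\epsilon_0\rangle=0$. Hence $\phi_d(x+d)=\phi_d(x)$, that is, $\phi_d$ commutes with $\tau_d$. This is the known description of first order deformations of Fourier matrices \cite{TZ08,Ban14}.

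\begin{definition}\label{def:full}
An element $d\in V\setminus\{0\}$ is \emph{full} for the deformation $H(t)$ if the constants and the functions
\[
\psi_{d,w}:x\mapsto\phi_d(x+w)-\phi_d(x),\qquad w\in V,
\]
span the space of all functions that are constant on the cosets of $\langle d\rangle$.
\end{definition}

\begin{example}\label{ex:full}
If $\phi_d$ is a constant plus a non-zero multiple of the indicator function of one coset of $\langle d\rangle$, then $d$ is full. Indeed, the $\psi_{d,w}$ then span the functions on $V/\langle d\rangle$ with sum zero.
\end{example}

\begin{proposition}\label{prop:limit}
Let $H(t)$ be a deformation of $F_V$. Let $t_m\to 0$ be non-zero parameters, and let $\xi_m\in\Fix_k(H(t_m))$ converge to $\xi$. Then $\xi$ is fixed by all translations, and by $Q_{\tau_d}$ for every full element $d$ of prime order.
\end{proposition}

\begin{proof}
\textbf{The equations:}
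For $v,w\in V$, let $P^{vw}(t)$ be the scalar $V\times V$ matrix with entries
\[
P^{vw}(t)_{xy}=\langle P_{xy}(t)\epsilon_w,\epsilon_v\rangle=\langle\eta_{xy}(t),\epsilon_v\rangle\,\overline{\langle\eta_{xy}(t),\epsilon_w\rangle},
\]
and put
\[
L^{vw}(t)=\sum_{v_1,\dotsc,v_{k-1}\in V}P^{vv_1}(t)\ot P^{v_1v_2}(t)\ot\dotsm\ot P^{v_{k-1}w}(t).
\]
Taking matrix coefficients in \eqref{eq:fix}, we obtain
\begin{equation}\label{eq:L}
L^{vw}(t_m)\,\xi_m=\delta_{vw}\,\xi_m .
\end{equation}

\textbf{Order zero:}
By \eqref{eq:eta} we have $P^{vw}(0)=\delta_{vw}\tau_v$, and so $L^{vw}(0)=\delta_{vw}\tau_v^{\ot k}$. Passing to the limit in \eqref{eq:L} for $v=w$ shows that $\xi$ is fixed by all translations.

\textbf{Order one:}
Let $v=w+d$ with $d\neq 0$. Since $L^{vw}(0)=0$, we may divide \eqref{eq:L} by $t_m$ before passing to the limit. This gives $\dot L^{vw}\xi=0$. From \eqref{eq:eta} and $\overline{\phi_{-d}}=\phi_d$ we get
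\[
\dot P^{vw}_{xy}=\ri\bigl(\phi_d(x)-\phi_d(y)\bigr)\bigl(\delta_{x-y,w}-\delta_{x-y,v}\bigr).
\]
As $\phi_d(y+v)=\phi_d(y+w)$, this reads $\dot P^{vw}=\ri\,\tau_w(1-\tau_d)\psi_{d,w}$. By the product rule,
\[
\dot L^{vw}=\sum_{l=1}^k\tau_v^{\ot(l-1)}\ot\dot P^{vw}\ot\tau_w^{\ot(k-l)}=\ri\,\tau_w^{\ot k}\,\partial_{\tau_d,\psi_{d,w}} .
\]
Thus $\partial_{\tau_d,\psi}\,\xi=0$ for $\psi=\psi_{d,w}$. By \eqref{eq:basic} the same holds for $\psi=1$. If $d$ is full and of prime order, then Proposition \ref{prop:words} shows that $Q_{\tau_d}$ fixes $\xi$.
\end{proof}

\begin{remark}
If $V=\langle d\rangle\oplus W$ with $d$ full of order $p$, the proposition says that $\xi$ is fixed by the semi-direct product $\Cstar(\Gamma_{p,|W|})\Join\cont(W)$. This is the quantum group that Banica and Bichon found for a generic deformed tensor product of $F_W$ and $F_{\ZZ_p}$ \cite{BB15}. Here $H(t)$ need not be a deformed tensor product, and the same vector $\xi$ works for all full elements.
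\end{remark}

\begin{theorem}\label{thm:criterion}
Let $V$ be an abelian group of composite order $N\geq 6$, and let $H(t)$, $t\in U$, be a deformation of $F_V$. Assume that $V$ is generated by full elements of prime order. Then for every $k$ we have $\Fix_k(H(t))=\NC_k$ outside a discrete subset of $U$. In particular, $G_{H(t)}=\rS_N^+$ for all but countably many $t\in U$.
\end{theorem}

\begin{proof}
The space $\Fix_k(H(t))$ is the kernel of a matrix that depends real analytically on $t$. A minor of this matrix either vanishes identically or has a discrete set of zeros. So $\dim\Fix_k(H(t))$ equals its minimal value $\nu$ outside a discrete set. Choose non-zero parameters $t_m\to 0$ outside this set. By compactness of the Grassmannian, we may assume that the spaces $\Fix_k(H(t_m))$ converge to a subspace $E$ of dimension $\nu$. Proposition \ref{prop:limit} and Corollary \ref{cor:generation} give $E\subset\NC_k$. So $\nu\leq\dim\NC_k$. Since $\NC_k\subset\Fix_k(H(t))$ for all $t$, the first assertion follows. The second one follows from Theorem \ref{thm:hopf-image}.
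\end{proof}

\section{Applications}\label{sec:applications}

\subsection{Orders with at least three prime factors}

Let $N=p_1\dotsm p_r$ with $r\geq 3$ primes, not necessarily distinct. Let $V=\ZZ_{p_1}\oplus\dotsb\oplus\ZZ_{p_r}$ with standard generators $d_1,\dotsc,d_r$, and read indices modulo $r$. The cosets
\[
C_j=d_{j+1}+\langle d_j\rangle
\]
are pairwise disjoint. Indeed, a point of $C_j$ has a non-zero coordinate at $j+1$ and no non-zero coordinate outside $\{j,j+1\}$. So $C_j\cap C_{j'}\neq\emptyset$ with $j\neq j'$ would force $j'+1=j$ and $j+1=j'$, which is impossible for $r\geq 3$. For $q\in\TT$ we define
\begin{equation}\label{eq:Hq}
H^q_{x,\chi}=
\begin{cases}
q\,\chi(x)&\text{if } x\in C_j\text{ and }\chi(d_j)=1\text{ for some } j,\\
\chi(x)&\text{otherwise.}
\end{cases}
\end{equation}
Modifying disjoint sets of rows independently is a known way of introducing parameters into a Hadamard matrix, see \cite{Szo08,Goy13}.

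\begin{theorem}\label{thm:three-primes}
The matrix $H^q$ is a complex Hadamard matrix. For every $k$, we have $\Fix_k(H^q)=\NC_k$ for all $q\in\TT$ outside a finite set of algebraic numbers. In particular, $G_{H^q}=\rS_N^+$ whenever $q$ is transcendental.
\end{theorem}

\begin{proof}
The indicator function of $\{\chi\mid\chi(d_j)=1\}$ is $\pi_j=\frac{1}{p_j}\sum_{d\in\langle d_j\rangle}\epsilon_d$. So multiplication by $1+(q-1)\pi_j$ is a unitary operator that preserves $\operatorname{span}\{\epsilon_x\mid x\in C_j\}$. These spans are orthogonal to each other and to the remaining rows of $F_V$. Hence the rows of $H^q$ are orthogonal.

For the deformation $q=e^{\ri t}$, equation \eqref{eq:tangent} holds with $R_x=\sum_j1_{C_j}(x)\pi_j$. So $\phi_{d_j}=\frac{1}{p_j}1_{C_j}$, and every $d_j$ is full by Example \ref{ex:full}. By Theorem \ref{thm:criterion}, we have $\Fix_k(H^q)=\NC_k$ for some $q$. Since $\overline q=q^{-1}$, the coefficients of the linear system \eqref{eq:fix} for $H^q$ are Laurent polynomials in $q$ with algebraic coefficients. So one of its minors of size $N^k-\dim\NC_k$ is a non-zero Laurent polynomial of this kind. Outside its zeros we have $\Fix_k(H^q)=\NC_k$.
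\end{proof}

\begin{example}\label{ex:eight}
For $V=\ZZ_2^3$ we have $C_1=\{010,110\}$, $C_2=\{001,011\}$ and $C_3=\{100,101\}$. Listing rows and columns in binary order, we obtain from \eqref{eq:Hq} the matrix of Theorem \ref{thm:B}.
\end{example}

\subsection{Twice an odd prime}

Let $p$ be an odd prime and $\omega=e^{2\pi\ri/p}$. In $V=\ZZ_p\oplus\ZZ_2$, every coset of $\ZZ_p$ meets every coset of $\ZZ_2$, so the previous construction is not available. We use instead an ansatz that Karlsson introduced for $p=3$ \cite{Kar09}, and extend it to all $p$ by the inverse function theorem.

For $f:\FF_p^\times\to\TT$, consider the matrix $A_f=(f(jl))_{j,l\in\FF_p^\times}$. Let $J$ be the matrix of the same size with all entries equal to $1$, and put $f_0(x)=\omega^x$.

\begin{lemma}\label{lem:core}
There are functions $f_\sigma,g_\sigma:\FF_p^\times\to\TT$, depending real analytically on $\sigma$ near $0$ and both equal to $f_0$ at $\sigma=0$, such that $A=A_{f_\sigma}$ and $B=A_{g_\sigma}$ satisfy
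\[
AA^*+BB^*=2p\cdot 1-2J,\qquad AB^*=BA^*,
\]
and have all row sums equal to $-\sqrt{1+\sigma}$ and $-\sqrt{1-\sigma}$, respectively.
\end{lemma}

\begin{proof}
\textbf{The equations:}
Let $\mathcal T$ be the torus of functions $f:\FF_p^\times\to\TT$ with $f(-x)=\overline{f(x)}$. It has dimension $(p-1)/2$ and contains $f_0$. For a character $\theta$ of $\FF_p^\times$, put $\wh f(\theta)=\sum_xf(x)\theta(x)$. For $f,g\in\mathcal T$ we have
\begin{equation}\label{eq:mellin}
A_fA_g^*\,\overline\theta=\wh f(\theta)\,\overline{\wh g(\theta)}\;\overline\theta,\qquad
\wh f(\overline\theta)=\theta(-1)\,\overline{\wh f(\theta)},\qquad
\sum_\theta|\wh f(\theta)|^2=(p-1)^2 .
\end{equation}
In particular the row sum $\wh f(1)$ of $A_f$ is real. Define $\Phi:\mathcal T\times\mathcal T\to\RR^{p-1}$ by the following components.
\begin{enumerate}
\item[(a)] $|\wh f(\theta)|^2+|\wh g(\theta)|^2-2p$, for one $\theta$ from each of the $(p-1)/2$ sets $\{\theta,\overline\theta\}$ with $\theta\neq 1$.
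\item[(b)] $\operatorname{Im}\wh f(\theta)\overline{\wh g(\theta)}$, for one $\theta$ from each of the $(p-3)/2$ sets $\{\theta,\overline\theta\}$ with $\theta\neq\overline\theta$.
\item[(c)] $\frac12\bigl(\wh f(1)^2-\wh g(1)^2\bigr)$.
\end{enumerate}
By \eqref{eq:mellin}, replacing $\theta$ by $\overline\theta$ leaves (a) unchanged and changes the sign of (b). So the expression in (b) vanishes identically for real $\theta$. Moreover, $\wh f(1)^2+\wh g(1)^2-2$ is minus the sum of the expressions (a) over all $\theta\neq 1$. It follows that
\begin{equation}\label{eq:three}
A_fA_f^*+A_gA_g^*-(2p\cdot 1-2J),\qquad A_fA_g^*-A_gA_f^*,\qquad \wh f(1)^2+\wh g(1)^2-2
\end{equation}
are linear functions of the components (a) and (b).

The Gauss sums satisfy $|\wh f_0(\theta)|^2=p$ for $\theta\neq 1$, and $\wh f_0(1)=-1$. So $\Phi(f_0,f_0)=0$. If the differential of $\Phi$ at this point is invertible, then $(f_\sigma,g_\sigma)=\Phi^{-1}(0,\dotsc,0,\sigma)$ has all the required properties.

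\textbf{The differential:}
Source and target of $\Phi$ have the same dimension, so it suffices to prove injectivity. A tangent vector has the form $(\ri af_0,\ri bf_0)$ with $a,b:\FF_p\to\RR$ odd. Assume that it lies in the kernel. Then the derivatives of (c) and of the three expressions in \eqref{eq:three} vanish. Write $\tilde a(y)=\sum_xa(x)\omega^{xy}$. From (c) and the last expression in \eqref{eq:three} we get $\tilde a(1)=\tilde b(1)=0$. For $j\in\{2,\dotsc,p-1\}$, the derivative of the $(j,j-1)$ entry of $A_fA_g^*$ is
\[
\ri\sum_l\bigl(a(jl)-b((j-1)l)\bigr)\omega^l=\ri\Bigl(\tilde a\bigl(\tfrac1j\bigr)-\tilde b\bigl(\tfrac1{j-1}\bigr)\Bigr),
\]
and the other three products are treated in the same way. So the first two expressions in \eqref{eq:three} give
\[
(\tilde a+\tilde b)\bigl(\tfrac1j\bigr)=(\tilde a+\tilde b)\bigl(\tfrac1{j-1}\bigr)
\qquad\text{and}\qquad
(\tilde a-\tilde b)\bigl(\tfrac1j\bigr)=-(\tilde a-\tilde b)\bigl(\tfrac1{j-1}\bigr).
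\]
By induction on $j$, both $\tilde a$ and $\tilde b$ vanish on $\FF_p^\times$. They vanish at $0$ because $a$ and $b$ are odd. Hence $a=b=0$.
\end{proof}

\begin{proposition}\label{prop:two-p}
The Fourier matrix of $V=\ZZ_p\oplus\ZZ_2$ has a deformation for which $(1,0)$ and $(0,1)$ are both full.
\end{proposition}

\begin{proof}
\textbf{Construction:}
We index rows by $(j,\alpha)$ and columns by $(l,\beta)$, where $j,l\in\FF_p$ and $\alpha,\beta\in\{0,1\}$. So $F_V$ has the entries $\omega^{jl}(-1)^{\alpha\beta}$. Put
\[
F=\begin{pmatrix}1&1\\1&-1\end{pmatrix},\qquad
D=\begin{pmatrix}1&0\\0&e^{\ri t}\end{pmatrix},\qquad
Z=\tfrac12FDFDF .
\]
The matrix $Z/\sqrt2$ is unitary, and $Z=F$ at $t=0$. For small $t$ we can therefore write
\[
Z=\begin{pmatrix}\zeta_{00}\sqrt{1+\sigma}&\zeta_{01}\sqrt{1-\sigma}\\ \zeta_{10}\sqrt{1-\sigma}&\zeta_{11}\sqrt{1+\sigma}\end{pmatrix},
\qquad\zeta_{00}\overline{\zeta_{10}}+\zeta_{01}\overline{\zeta_{11}}=0,
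\]
where $\sigma\in\RR$ and $\zeta_{\alpha\beta}\in\TT$ depend real analytically on $t$. Take $A$ and $B$ from Lemma \ref{lem:core} for this value of $\sigma$. We define $H(t)$ by its $2\times 2$ blocks
\[
H_{00}=F,\qquad H_{0l}=DF,\qquad H_{j0}=FD,\qquad
H_{jl}=\begin{pmatrix}\zeta_{00}A_{jl}&\zeta_{01}B_{jl}\\ \zeta_{10}B_{jl}&\zeta_{11}A_{jl}\end{pmatrix}
\qquad(j,l\neq 0).
\]
All entries have modulus one, and $H(0)=F_V$.

\textbf{Orthogonality:}
The two rows with $j=0$ are orthogonal. For $j\neq 0$, the row sums of $A$ and $B$ give $\sum_{l\neq 0}H_{jl}=-Z$. Hence
\[
\sum_lH_{jl}H_{0l}^*=FDF-ZFD^*=0 .
\]
Now consider the inner product of the rows $(j,\alpha)$ and $(j',\alpha')$ with $j,j'\neq 0$. The columns with $l=0$ contribute $2\delta_{\alpha\alpha'}$. If $\alpha=\alpha'$, the other columns contribute $(AA^*+BB^*)_{jj'}=2p\,\delta_{jj'}-2$. If $(\alpha,\alpha')=(0,1)$, they contribute $\zeta_{00}\overline{\zeta_{10}}\,(AB^*-BA^*)_{jj'}=0$. So $H(t)$ is a complex Hadamard matrix.

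\textbf{The tangent vector:}
We have $\dot Z=F\dot D+\dot DF$, that is, $\dot Z_{\alpha\beta}=\ri(\alpha+\beta)F_{\alpha\beta}$. Hence $\dot\sigma=0$, so $A$ and $B$ are constant to first order. We find
\[
R_{(j,\alpha)}(l,\beta)=\alpha\,(1-\delta_{l,0})+\beta\,(1-\delta_{j,0}).
\]
Substituting $\delta_{l,0}=\frac1p\sum_m\omega^{ml}$ and $\beta=\frac12(1-(-1)^\beta)$ gives
\[
\phi_{(1,0)}(j,\alpha)=-\frac{\alpha}{p}\qquad\text{and}\qquad\phi_{(0,1)}(j,\alpha)=\frac{\delta_{j,0}-1}{2}.
\]
By Example \ref{ex:full}, both elements are full.
\end{proof}

\subsection{Hadamard subfactors with principal graph $A_\infty$}

We can now collect our results.

\begin{theorem}\label{thm:main}
Let $N\geq 6$ be even, or let $N$ have at least three prime factors, counted with multiplicity. Then there is a real analytic curve $H(t)$ of complex Hadamard matrices of order $N$ such that, for all but countably many $t$, we have $G_{H(t)}=\rS_N^+$ and the subfactor $M_{H(t)}\subset M$ has Temperley--Lieb standard invariant and principal graph $A_\infty$.
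\end{theorem}

\begin{proof}
If $N$ has at least three prime factors, use Theorem \ref{thm:three-primes}. Otherwise $N=2p$ for an odd prime $p$, and we apply Theorem \ref{thm:criterion} to the deformation of Proposition \ref{prop:two-p}. The statement on subfactors follows from Theorem \ref{thm:subfactor}.
\end{proof}

The graph $A_\infty$ has norm $2<\sqrt N$, so these hyperfinite subfactors are not amenable. The exceptional sets in Theorem \ref{thm:three-primes} are finite, which also gives information on matrices whose entries are roots of unity.

\begin{corollary}
Let $N$ have at least three prime factors and let $k\geq 1$. Then there is a Hadamard matrix $H$ of order $N$ whose entries are roots of unity and such that $M_H'\cap M_{l-1}$ is the Temperley--Lieb algebra for all $l\leq k$.
\end{corollary}

\begin{proof}
Take $H=H^q$ for a root of unity $q$ outside the first $k$ exceptional sets of Theorem \ref{thm:three-primes}.
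\end{proof}

\begin{remark}
The lower bound in Theorem \ref{thm:main} is sharp. By \cite{Haa97}, a complex Hadamard matrix of order $3$ or $5$ is equivalent to a Fourier matrix, and one of order $4$ is equivalent to a deformed tensor product of two copies of $F_{\ZZ_2}$. In each case $\Fix_2(H)$ is strictly larger than $\NC_2$. So $6$ is the least order $N\geq 3$ in which $G_H=\rS_N^+$ occurs.
\end{remark}

\end{document}
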